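# Transport modes and rough solutions of quasilinear hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Symmetrizable quasilinear hyperbolic systems on $\mathbb R^n$ are locally well posed in $H^s$ for $s>n/2+1$. We determine when this classical exponent can be lowered. The obstruction comes from transport modes, that is, eigenvalues that are linear in the frequency. For real-analytic systems of constant multiplicity with $n\ge2$, we prove that well-posedness, including Lipschitz dependence in $L^2$, holds for some $s<n/2+1$ if and only if the transport modes satisfy a null condition. Necessity requires no assumption on multiplicities. Sufficiency allows arbitrary crossings among the other eigenvalues, and the solutions need not be Lipschitz. As applications, we go below the classical exponent for every strongly elliptic hyperelastic material, and for Maxwell's equations in every nonlinear crystal with convex energy. When the null condition fails, we show that Hölder regularity of the transport part of the data restores control of the lifespan.

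## 1. Introduction and overview of the main results

This paper concerns first-order quasilinear systems in $n\ge2$ space dimensions:
$$\partial_tU+A^j(U)\partial_jU=0.\tag{1.1}$$
Here $U$ takes values in an open set $\mathcal O\subset\mathbb R^N$ of *states*, the real matrices $A^j$ are smooth on $\mathcal O$, and repeated indices are summed. We write $A(V,\xi)=\xi_jA^j(V)$. We always assume that (1.1) is *symmetrizable*: there is a positive definite Hermitian matrix $S(V,\xi)$, smooth for $\xi\neq0$ and homogeneous of degree $0$ in $\xi$, such that $SA$ is Hermitian. This covers Friedrichs-symmetric systems, and systems with real semisimple eigenvalues of constant multiplicity.

The theory initiated by Kato [Ka] solves (1.1) in $H^s$ for $s>n/2+1$, the range in which $H^s$ controls the Lipschitz norm. For Burgers' equation this range is optimal. For quasilinear wave equations it is not, because of dispersion. Our goal is to find the property of the matrices $A^j$ that separates the two behaviors.

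**Theorem 1.1 (When the classical exponent can be lowered; heuristic version).** *If the non-dispersive modes of (1.1) do not cross its other modes, then (1.1) is well posed in some $H^s$ with $s<n/2+1$ exactly when these modes have no resonant quadratic self-interaction.*

The precise version is Theorem 1.2. Three aspects of it deserve emphasis.

- No curvature assumption is made on the characteristic variety. Conical points, inflections and any number of wave speeds are allowed.
- The positive result needs no extra regularity for any part of the data. Its solutions may fail to be Lipschitz at every time.
- The criterion is an algebraic identity for $A$ and its first derivatives.

### 1.1. Transport modes, the null condition, and well-posedness

**Definition 1.1 (Transport velocities and transport waves).** A vector $Z\in\mathbb R^n$ is a *transport velocity* at the state $V$ if $Z\cdot\xi$ is an eigenvalue of $A(V,\xi)$ for every $\xi$. The associated *transport waves* are the functions $f\in H^\infty(\mathbb R^n)$ with $(A^j(V)-Z^j)\partial_jf=0$. We denote by $\Pi_{V,Z}$ the Fourier multiplier whose symbol is the spectral projection of $A(V,\xi)$ for the eigenvalue $Z\cdot\xi$. It is bounded on $L^2$ by symmetrizability.

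**Definition 1.2 (Null condition).** The *null condition* holds at $V$ if, for every transport velocity $Z$ at $V$ and every associated real transport wave $f$,
$$\Pi_{V,Z}\big(dA^j(V)[f]\,\partial_jf\big)=0.\tag{1.2}$$
In particular, it holds if there is no transport velocity at $V$.

**Definition 1.3 (Well-posedness).** Let $s>n/2$ and let $\mathcal N\subset\mathcal O$ be open. The system is *well posed in $H^s$ on $\mathcal N$* if for each compact $K\subset\mathcal N$ and each $M>0$ there are $T,C>0$ with the following property. Let $V_\infty\in K$ be a constant state. Let $U_0,U_0'\in V_\infty+H^\infty$ take values in $K$ and lie within $H^s$-distance $M$ of $V_\infty$. Then the corresponding smooth solutions exist on $[0,T]$, and there
$$\|U(t)-V_\infty\|_{H^s}\le C,\qquad\|U(t)-U'(t)\|_{L^2}\le C\|U_0-U_0'\|_{L^2}.\tag{1.3}$$

These are the estimates that the classical theory provides for $s>n/2+1$; see [IT1].

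**Definition 1.4 (Regular states).** A state $U_*$ is *regular* in either of the following cases.

- **(R0)** There is no transport velocity at $U_*$. We then set $m=0$.
- **(R1)** There is a transport velocity $Z_*$ at $U_*$, and $Z_*\cdot\xi$ extends to a continuous eigenvalue $\tau(V,\xi)$ of constant multiplicity $m$, for $V$ near $U_*$ and all $\xi\ne0$. In addition, either $\tau(V,\cdot)$ is linear for all $V$ near $U_*$, or the $A^j$ are real-analytic near $U_*$.

### 1.2. Statement of the main results

**Theorem 1.2 (Criterion for well-posedness below the classical exponent).**

**(a)** *If (1.1) is well posed in $H^s$ on $\mathcal N$ for some $s\in(\frac n2,\frac n2+1)$, then the null condition holds at every state of $\mathcal N$.*

**(b)** *Let $U_*$ be regular, and let the null condition hold at all states near $U_*$. Then there are a neighborhood $\mathcal N$ of $U_*$ and an $\epsilon>0$ such that (1.1) is well posed in $H^s$ on $\mathcal N$ whenever $\frac n2+1-\epsilon<s<\frac n2+1$.*

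*Moreover, each $U_0\in V_\infty+H^s$ with values in a compact set $K\subset\mathcal N$ launches a solution in $C([0,T];V_\infty+H^s)$, where $T$ depends only on $K$ and $\|U_0-V_\infty\|_{H^s}$. The solution depends continuously on $U_0$. It is unique among solutions in $L^\infty(0,T;V_\infty+H^s)$ with values in a compact subset of $\mathcal N$.*

**(c)** *In case (R0), and in case (R1) with $\tau$ linear, one can take*
$$\epsilon=\frac1{4d+1},\qquad d=\max\{N-m,2\}.\tag{1.4}$$
*With this $\epsilon$, the conclusions of (b) hold on any open set $\mathcal N$ on which there is no transport velocity. They also hold on any open set on which a fixed $Z_*\cdot\xi$ is an eigenvalue of constant multiplicity $m$ and the null condition holds.*

If all eigenvalues have constant multiplicity and the coefficients are analytic, then every state is regular. We therefore obtain a complete answer for this class.

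**Corollary 1.3 (Systems of constant multiplicity).** *A real-analytic system with real semisimple eigenvalues of constant multiplicity is well posed near $U_*$ in some $H^s$ with $\frac n2<s<\frac n2+1$ if and only if the null condition holds near $U_*$.*

**Corollary 1.4 (Elasticity and crystal optics).** *Consider*
$$\partial_tU+J^j\partial_j\big(\nabla\mathcal E(U)\big)=0,$$
*where the $J^j$ are constant symmetric matrices and $J(\xi)=\xi_jJ^j$ has constant rank $d$ for $\xi\ne0$, with $2\le d<N$. Suppose that $\mathcal E$ is smooth and that $\mathcal E''(V)$ is positive definite on $\operatorname{Ran}J(\xi)$ for all $V\in\mathcal O$ and $\xi\neq0$. Then the conclusions of Theorem 1.2(b) hold on $\mathcal O$ with $\epsilon=1/(4d+1)$. For $n=3$ this includes:*

1. *hyperelasticity, $\partial_tF=\nabla v$, $\partial_tv=\operatorname{div}DW(F)$, for any stored energy satisfying the strict Legendre–Hadamard condition, with $s>\frac52-\frac1{25}$;*
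2. *Maxwell's equations $\partial_tD=\operatorname{curl}H$, $\partial_tB=-\operatorname{curl}E$, $(E,H)=\nabla\mathcal E(D,B)$, for any $\mathcal E$ with $\mathcal E''>0$, with $s>\frac52-\frac1{17}$.*

*No constraint is imposed on $\operatorname{curl}F$, $\operatorname{div}D$ or $\operatorname{div}B$.*

*Proof.* We have $A=J\mathcal E''$. Its kernel is the $\mathcal E''$-orthogonal complement of $\operatorname{Ran}J$. On $\operatorname{Ran}J$, the matrix $A$ is invertible and is symmetric for the inner product $\mathcal E''$. Let $\Pi$ project onto the kernel along $\operatorname{Ran}J$. Then $S=(I-\Pi)^T\mathcal E''(I-\Pi)+\Pi^T\Pi$ is a symmetrizer, and $0$ is an eigenvalue of constant multiplicity $N-d$.

There is no other transport velocity $Z$, because the nonzero eigenvalues stay away from $0$ on the unit sphere, while $Z\cdot\xi$ vanishes somewhere on it. Finally, $dA^j[f]\partial_jf=\frac12J^j\partial_j(\mathcal E'''[f,f])$ and $\Pi J=0$, which gives (1.2). Apply Theorem 1.2(c). In the two examples, $d=6$ and $d=4$. ∎

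For the compressible Euler equations, divergence-free velocity fields $f$ are transport waves. For them, (1.2) would say that $f\cdot\nabla f$ is always a gradient, which is false. The next theorem treats such systems. In it, $P_\lambda$ is a Littlewood–Paley projection.

**Theorem 1.5 (Control of the lifespan when the transport part is Hölder).** *Suppose that $Z(V)\cdot\xi$, with $Z$ continuous, is an eigenvalue of constant multiplicity $m$ on an open set $\mathcal N$, and let $\Pi(V,\xi)$ be its spectral projection. Let $\epsilon$ be given by (1.4), let $\frac n2+1-\epsilon<s<\frac n2+1$, and let $\alpha>0$. Then the lifespan of a smooth solution whose datum takes values in a compact $K\subset\mathcal N$ is bounded below in terms of $K$, $\|U_0-V_\infty\|_{H^s}$, and*
$$D_\alpha:=\sup_{\lambda\ge2}\ \sup_x\ \lambda^\alpha\big|\big(\Pi(V,D)P_\lambda\nabla U_0\big)(x)\big|_{V=U_0(x)}.$$

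**Remark 1.1 (What is not claimed).** We do not claim that the values of $\epsilon$ are optimal. Part (a) shows that at least one requirement of Definition 1.3 fails; it does not assert the failure of mere continuity of the solution map. Part (b) says nothing about states at which a transport eigenvalue crosses another eigenvalue. Subsection 2.3 indicates why a hypothesis is needed there.

### 1.3. General remarks and relation to earlier work

For the classical theory we refer to [Ka, Ma], and for symbolic symmetrizers to [Tay, Me]. For quasilinear wave equations, the exponent was first lowered by Bahouri–Chemin [BC] and Tataru [Ta]. The optimal result in low dimensions is due to Smith–Tataru [ST]; see Lindblad [Li] for counterexamples.

Our starting point is the work of Disconzi–Luo–Mazzone–Speck [DLMS] on compressible Euler flow. They separate the flow into a wave part, which obeys Strichartz estimates, and a transport part. They describe the latter by modified variables that solve transport equations without derivative loss, and they exploit the transversality of particle paths to sound cones. Their theorem, like those of Wang [W], Andersson–Zhang [AZ] and Zhang [Z2], requires extra regularity of the vorticity.

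We use the same splitting for a general system, and Theorem 1.5 is the direct analog of their result. For Theorem 1.2(b) we use transversality in the opposite direction: we bound the flux of the *wave* part through slabs that move with the *transport* part. Together with the null condition, this removes the need for extra regularity.

The other results below the classical exponent that we know of concern particular systems with several speeds. These include Maxwell's equations under structural assumptions on the material law [SS1, SS2], special elastic materials [AK, ACYu], and incompressible magnetohydrodynamics [Z1, G]. In [Z1] the gain comes from a null structure of non-dispersive waves. Counterexamples for particular fluid systems are in [BL, ACYin]. For the equations that they treat, these works give larger gains or stronger forms of ill-posedness than ours. We know of no earlier general criterion, and of no earlier result below the classical exponent for arbitrary anisotropic materials.

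Several tools are borrowed. Proving Strichartz estimates on short, frequency-dependent time intervals goes back to [BC, Ta]. Our decay estim uses the classical decomposition into plane waves [J]. Bilinear $L^2$ bounds replace Lipschitz control in the work of Ifrim–Tataru on quasilinear Schrödinger flows [IT2]. We also use Bony's paralinearization [Bo], a singular limit in the manner of Klainerman–Majda [KM], and the error formula for Lipschitz semigroups from [Br].

We take the following classical facts as known [Tay, Me]. A datum in $V_\infty+H^\infty$ with values in a compact subset of $\mathcal O$ launches a unique smooth solution, which depends smoothly on parameters in the datum. This solution continues as long as it stays in a compact subset of $\mathcal O$ and is bounded in one $H^\sigma$ with $\sigma>n/2+1$.

### 1.4. Outline of the paper

- Section 2 discusses a model problem.
- Section 3 fixes the parameters, bootstrap assumptions and notation.
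- Sections 4 and 5 contain the energy, Strichartz and bilinear estimates for the wave part.
- Section 6 treats the transport part and the source terms.
- Section 7 closes the bootstrap and proves Theorem 1.2(b) and (c).
- Section 8 proves Theorem 1.2(a), and Section 9 proves Theorem 1.5.

## 2. A model problem

This section is motivation only and is not used later. For a scalar $a$ and an $\mathbb R^2$-valued $w$ on $\mathbb R^{1+2}$, consider
$$\partial_ta+\kappa_1a\,\partial_1a=0,\qquad\partial_tw+\kappa_2\partial_1w+(1+a)\begin{pmatrix}\partial_1&\partial_2\\ \partial_2&-\partial_1\end{pmatrix}w=0.$$

### 2.1. A self-interacting transport mode

If $\kappa_1\ne0$, the null condition fails. The datum $a=\delta f(x/\ell)$ has $H^s$ norm of order $\delta\ell^{1-s}$ and lifespan of order $\ell/\delta$. Thus no $s<2$ controls the lifespan.

### 2.2. A null transport mode

If $\kappa_1=\kappa_2=0$, then $a$ is static and never becomes Lipschitz. The energy of $w$ changes at a rate bounded by $\int|\nabla a||w|^2dx$. A piece of $a$ concentrated in a ball of radius $\nu^{-1}$ can have a gradient of size $\nu^{2-s}$. However, $w$ crosses that ball in time $\nu^{-1}$, so the total effect $\nu^{1-s}$ is small. The main work below is to exploit this when both parts are fully coupled.

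### 2.3. A crossing

If $\kappa_1=0$ and $\kappa_2=1$, the null condition holds but the state $0$ is not regular. Let $a=-\kappa x_1$ near the origin, cut off at scale $\ell$. Geometric optics produces wave packets with frequency along $e_1$ that remain near the origin and whose energy grows like $e^{\kappa t}$. Since $\|a\|_{H^s}\lesssim\kappa\ell^{2-s}$, this is incompatible with (1.3) for $s<2$.

## 3. Structure of the symbol, parameters, bootstrap assumptions, and notation

### 3.1. The wave and transport projections

The set of states that have a transport velocity is closed. Hence, for Theorem 1.2(b) and (c), it suffices to treat three settings. In each of them we assume the null condition.

- **(I)** No state in $\mathcal N$ has a transport velocity. We set $\Pi=0$.
- **(II)** $\tau=Z_*\cdot\xi$ is an eigenvalue of constant multiplicity on $\mathcal N$.
- **(III)** $\mathcal N$ is a small ball centered at a state $U_*$ that satisfies (R1).

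In (II) and (III), let $\Pi(V,\xi)$ be the spectral projection for $\tau$. In all cases put $\Pi_{\rm w}=I-\Pi$. In (II) and (III), write $\Pi_{\rm w}=\Pi_++\Pi_-$ according to the eigenvalues above and below $\tau$. By constant multiplicity, $\tau$ and these projections are smooth and homogeneous in $\xi$.

Let $Z(V)\cdot\xi$ be the projection of $\tau(V,\cdot)$ onto linear functions in $L^2(\mathbb S^{n-1})$, and let $\tau'=\tau-Z\cdot\xi$. Call $V$ *flat* if $\tau'(V,\cdot)=0$. Let $\varkappa(V)$ be the distance from $V$ to the set of flat states, with $\varkappa=0$ in (I).

In (III) we take the ball so small that our hypotheses hold on the concentric ball of triple radius, and we take the flat states from that larger ball. Since $U_*$ is flat, every $V\in\mathcal N$ has a nearest flat state. Shrinking the ball if necessary, we have in (II) and (III):
$$\pm\big(A(V,\omega)-Z(V')\cdot\omega\big)\ \text{has positive eigenvalues on }\operatorname{Ran}\Pi_\pm(V,\omega),\tag{3.1}$$
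for all $V,V'\in\mathcal N$ and $|\omega|=1$.

**Lemma 3.1 (Consequences of the null condition).** *Let $V$ be flat. Let $f,g$ be complex transport waves at $V$, and let $c$ lie in the span $E_V$ of all values of such waves. Then, with all coefficients evaluated at $V$,*
$$\Pi(D)\big(dA^j[f]\partial_jg+dA^j[g]\partial_jf\big)=0,\qquad\Pi(D)\,dA^j[c]\,\partial_jg=0.\tag{3.2}$$
*Moreover, $d\tau[c]=d\tau'[c]=0$ and $dZ[c]=0$. The space $E_V$ contains $\operatorname{Ran}\Pi(V,\eta)$ for all $\eta\neq0$.*

*Proof.* The first identity is the polarization of (1.2). Replace $f(x)$ in it by the transport wave $f(x_0+\delta x)$ and let $\delta\to0$. This gives the second identity, which says that $\Pi\,dA[c]\,\Pi=0$ at the level of symbols.

Differentiating $A\Pi=\tau\Pi$ gives $\Pi\,dA[c]\,\Pi=d\tau[c]\Pi$. Thus $d\tau[c]=0$, and hence $dZ[c]=0$ and $d\tau'[c]=0$. For the last claim, use transport waves whose Fourier transforms concentrate at $\eta$. ∎

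### 3.2. Decay for frozen coefficients and the choice of parameters

Fix real radial functions $\chi,\chi_1\in C_c^\infty(\mathbb R^n\setminus0)$ with $\chi=1$ on $\{\frac12\le|\eta|\le2\}$ and $\chi_1=1$ near $\operatorname{supp}\chi$. Let $d$ be as in (1.4).

**Lemma 3.2 (Decay without curvature assumptions).** *Locally uniformly in $V\in\mathcal N$, the inverse Fourier transform of $e^{-itA(V,\xi)}\Pi_{\rm w}S^{-1}\chi_1^2$ is bounded by $C|t|^{-1/d}$.*

*If $\varkappa\not\equiv0$, there is also an integer $q\ge1$ such that the inverse Fourier transform of $e^{-itA(V,\xi)}S^{-1}\chi_1^2$ is bounded by $C(\varkappa(V)^q|t|)^{-1/N}$.*

*Proof.* Write $(t,x)=\varrho(a,y)$ with $(a,y)\in\mathbb S^n$, so that $\varrho\ge|t|$. In polar coordinates, the first kernel is a constant multiple of
$$\int_{\mathbb S^{n-1}}\widehat\psi\Big(\varrho\big(aA(V,\omega)-y\cdot\omega\big)\Big)\Pi_{\rm w}S^{-1}\,d\omega,$$
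where $\psi(h)=\chi_1(h)^2h^{n-1}\in C_c^\infty(0,\infty)$.

Let $p(\xi)$ be the determinant of $aA(V,\xi)-y\cdot\xi$ on $\operatorname{Ran}\Pi_{\rm w}$. It is smooth for $\xi\ne0$ and homogeneous of degree $k=N-m$; we may assume $k\geq1$. The matrix $A$ is diagonalizable with bounded condition number, so the integrand is $O(\langle\varrho p(\omega)\rangle^{-2})$.

Suppose that $|\partial_e^kp|\ge\delta$ on $\{1\le|\xi|\le2\}$ for some unit vector $e$. If $|g^{(k)}|\ge\delta$ on an interval, then $\{|g|\le h\}$ has measure at most $C_k(h/\delta)^{1/k}$; see [CCW]. We apply this on lines parallel to $e$ and use homogeneity. The set $\{\omega:|p(\omega)|\le h\}$ then has measure $O((h/\delta)^{1/k})$, so the integral is $O((\delta\varrho)^{-1/k})$.

In setting (I), $p$ is a polynomial, and it is nonzero by hypothesis. If $V$ is flat, $p$ is again a polynomial, because $(\zeta-Z\cdot\xi)^m$ divides $\det(\zeta-A(V,\xi))$. It is clearly nonzero if $a=0$. If $a\neq0$, it does not vanish at any $\xi\ne0$ orthogonal to $y-aZ$, since $Z\cdot\xi$ is not an eigenvalue on $\operatorname{Ran}\Pi_{\rm w}$.

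In all these cases $\partial_e^kp=k!\,p(e)\neq0$ for some $e$. By continuity and compactness we can choose $\delta$ uniformly in $(a,y)$ and locally uniformly in $V$. In (III) this requires shrinking the ball once more. The kernel is also bounded, so the first claim follows.

If $\varkappa\not\equiv0$, the coefficients are analytic. We repeat the argument with the polynomial
$$P(\xi)=\det(aA-y\cdot\xi)=(a\tau-y\cdot\xi)^mp(\xi).$$
Since $p\ne0$ almost everywhere, $P\equiv0$ forces $V$ to be flat. By Łojasiewicz's inequality [Lo], on a compact set the modulus of a real-analytic function is bounded below by a power of the distance to its zero set. Applied to the function $\int_{\mathbb S^{n-1}}P^2d\omega$ of $(V,a,y)$, this gives $\max_{|e|=1}|P(e)|\gtrsim\varkappa(V)^q$. So we may take $\delta\approx\varkappa(V)^q$. ∎

We now fix
$$\epsilon=\frac1{4d+1}\ \text{ if }\varkappa\equiv0,\qquad\epsilon=\frac1{4(N+q)+1}\ \text{ otherwise},$$
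and $s\in(\frac n2+1-\epsilon,\frac n2+1)$. In both cases $\epsilon\le\frac1{4d+1}\le\frac19$.

### 3.3. Bootstrap assumptions and conventions for constants

Until Subsection 7.2, $U$ is a smooth solution on $[0,T]$, with $T\le1$, such that
$$U([0,T]\times\mathbb R^n)\subset K_1,\qquad\|U-V_\infty\|_{L^\infty H^s}\le M_1,\tag{3.3}$$
where $K_1\subset\mathcal N$ is compact. The constant $C_0$ depends on $K_1$ but **not** on $M_1$. All other constants may depend on both.

We cut off all functions of the state outside a compact neighborhood of $K_1$ and of the relevant nearest flat states. They are then globally smooth. Mixed norms are taken over $[0,T]\times\mathbb R^n$.

### 3.4. Littlewood–Paley projections and paralinearization

Frequencies are dyadic numbers $\ge1$. The projection $P_1$ contains the low frequencies. For $\lambda\geq2$, the symbol of $P_\lambda$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$. We write $u_\lambda=P_\lambda u$ and $U_\lambda=P_\lambda(U-V_\infty)$. A *block of frequency $\lambda$* is a function in $C^1([0,T];H^\infty)$ whose spatial spectrum lies in the support of the symbol of $P_\lambda$.

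Fix a large $\lambda_0=\lambda_0(K_1,M_1)$. For $\lambda\ge\lambda_0$ set
$$\bar U=V_\infty+\sum_{\mu\le\lambda/16}U_\mu,\qquad L_\lambda=\partial_t+A^j(\bar U)\partial_j.$$
By (3.3), $\|U_\mu\|_{L^\infty}\lesssim\mu^{\epsilon-1}$. Therefore $\bar U$ stays close to $K_1$, and
$$\begin{gathered}|U(t,x)-U(t,y)|\lesssim|x-y|^{1-\epsilon},\qquad|U-\bar U|\lesssim\lambda^{\epsilon-1},\\ |P_{\le\lambda/16}A^j(U)-A^j(\bar U)|\lesssim\lambda^{2\epsilon-2}.\end{gathered}\tag{3.4}$$
For the last bound, expand $A^j(U(y))$ to second order about $\bar U(x)$. The linear term averages to zero.

**Lemma 3.3 (Paralinearization).** *Let $\Theta$ be smooth and let $\sigma\ge s$. The remainders*
$$\mathcal R=P_\mu(\Theta(U)\nabla U)-\Theta(U)\nabla U_\mu,\qquad\mathcal R=\mu\big(P_\mu A^j(U)-dA^j(U)[U_\mu]\big)\quad(\mu\ge2)$$
*satisfy, at each time,*
$$\|\mathcal R\|_{L^2}+\mu^{-n/2}\|\mathcal R\|_{L^\infty}\lesssim\mu^{\epsilon-\sigma}\|U-V_\infty\|_{H^\sigma}.\tag{3.5}$$

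*Proof.* Let $p\in\{2,\infty\}$. Split $\Theta(U)=\Theta^{lo}+\Theta^{hi}$ at frequency $\mu/16$, with the constant $\Theta(V_\infty)$ placed in $\Theta^{lo}$. Then $|\nabla\Theta^{lo}|\lesssim\mu^\epsilon$ and $|\Theta^{hi}|\lesssim\mu^{\epsilon-1}$. Hence $[P_\mu,\Theta^{lo}]\nabla U$ and $\Theta^{hi}\nabla U_\mu$ have $L^p$ norms $\lesssim\mu^\epsilon\sum_{\mu'\sim\mu}\|U_{\mu'}\|_{L^p}$. Also,
$$\|P_\mu(\Theta^{hi}\nabla U)\|_{L^p}\lesssim\sum_{\mu'>\mu/16}(\mu')^\epsilon\,\|P_{\mu'}(\Theta(U)-\Theta(V_\infty))\|_{L^p}.$$
Bernstein's inequality and Moser's estimate $\|\Theta(U)-\Theta(V_\infty)\|_{H^\sigma}\lesssim\|U-V_\infty\|_{H^\sigma}$ give (3.5) for the first remainder.

For the second, recover $P_\mu A^j(U)$ and $U_\mu$ from their gradients by convolution with a kernel at scale $\mu^{-1}$, whose $L^1$ norm is $O(\mu^{-1})$. Apply the first case to the gradient of $P_\mu A^j(U)$. Then commute $dA^j(U)$ with the convolution, using (3.4). ∎

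Let $\mathsf r_\mu(t)$ be the sum of the left side of (3.5) over the finitely many remainders used below. Taking $\sigma=s$, we obtain $\mu^{n/2}\mathsf r_\mu\lesssim\mu^{2\epsilon-1}$ and
$$\partial_tU_\mu=-A^j(U)\partial_jU_\mu+O(\mu^{2\epsilon-1}).\tag{3.6}$$

### 3.5. Majorants, symbolic calculus, and the size of a block

For $a\in C_c^\infty(\mathbb R^N\times\mathbb R^n)$ and $\lambda\ge\lambda_0$, define
$$\operatorname{Op}(a)f(t,x)=\big(a(V,D/\lambda)f\big)(t,x)\big|_{V=\bar U(t,x)}.$$
Let $\rho_\lambda(x)=\lambda^n\langle\lambda x\rangle^{-n-3}$. For a block $f$ of frequency $\lambda$, define the *majorant* and the *wave majorant* by
$$[f]=\rho_\lambda*|f|,\qquad[f]_{\rm w}=\rho_\lambda*|\operatorname{Op}(\chi\Pi_{\rm w})f|+\lambda^{-1/2}[f].$$
For $\lambda<\lambda_0$ we put $[f]_{\rm w}=[f]$. We have $|\nabla^kf|\lesssim\lambda^k[f]$ and $[f]_{\rm w}\lesssim[f]$.

Both majorants are *tempered*: moving from $x$ to $y$ changes them by at most a factor $C\langle\lambda(x-y)\rangle^{n+3}$. Convolution with $\rho_\lambda$ increases them by at most a constant factor. The kernels of our operators are Schwartz functions at scale $\lambda^{-1}$, so they absorb any power of $\langle\lambda(x-y)\rangle$. We use these facts without further comment.

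Set
$$H=1+\sum_{\mu\le\lambda/16}[\nabla U_\mu],\qquad H_{\rm w}=1+\sum_{\mu\le\lambda/16}\big([\nabla U_\mu]_{\rm w}+\varkappa(U)[\nabla U_\mu]\big).$$
By (3.4), both are tempered at scale $\lambda^{-1}$. By (3.6), $|\partial_{t,x}\bar U|\lesssim H\lesssim\lambda^\epsilon$. For an operator $\mathbf A$, we write $\mathbf A=O(h)$ if $|\mathbf Af|\lesssim h\,\rho_\lambda*|f|$ pointwise.

**Lemma 3.4 (Symbolic calculus).** *For symbols $a,b$ and a scalar function $\phi$:*

1. *$\operatorname{Op}(a)=O(1)$ and $[\partial_t,\operatorname{Op}(a)]=O(H)$.*
2. *$\operatorname{Op}(a)\operatorname{Op}(b)-\operatorname{Op}(ab)$ and $\operatorname{Op}(a)^*-\operatorname{Op}(a^*)$ are $O(\lambda^{-1}H)$. The first is $O(\lambda^{-1}\varkappa(\bar U)H)$ if $a$ vanishes at flat states.*
3. *$[\operatorname{Op}(a),\phi]=O(\lambda^{-1}\|\nabla\phi\|_{L^\infty})$, and*
$$i\lambda[\operatorname{Op}(a),\phi]=\partial_j\phi\operatorname{Op}(\partial_{\eta_j}a)+O(\lambda^{-1}\|\nabla^2\phi\|_{L^\infty}).$$

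*Proof.* The kernel of $\operatorname{Op}(a)$ is $k_a(\bar U(x),x-y)$, where $k_a(V,z)=\lambda^n\check a(V,\lambda z)$. This gives (1). The two kernels in (2) are
$$\int k_a(\bar U(x),x-z)\big\{k_b(\bar U(z),z-y)-k_b(\bar U(x),z-y)\big\}dz$$
and $k_{a^*}(\bar U(y),x-y)-k_{a^*}(\bar U(x),x-y)$. Now use $|\bar U(x)-\bar U(z)|\lesssim|x-z|\langle\lambda(x-z)\rangle^{n+3}H(x)$. For (3), Taylor expand $\phi(y)-\phi(x)$. ∎

**Lemma 3.5 (Freezing the wave projection).** *Let $f$ be a block of frequency $\lambda\ge\lambda_0$, let $a\in C_c^\infty(\mathbb R^n)$, and let $V$ be a state. Then*
$$|a(D/\lambda)\Pi_{\rm w}(V,D)f(x)|\lesssim[f]_{\rm w}(x)+|V-U(x)|\,[f](x).\tag{3.7}$$
*If the symbol $b(V,\eta)$ satisfies $b\Pi=0$ at flat states, and $|V-U(x)|\lesssim\lambda^{-1/2}$, then*
$$|b(V,D/\lambda)f(x)|\lesssim[f]_{\rm w}(x)+\varkappa(U(x))[f](x).\tag{3.8}$$

*Proof.* At a point $z$, the functions $\Pi_{\rm w}(V,D)f$ and $\operatorname{Op}(\chi\Pi_{\rm w})f$ differ by $O(|V-\bar U(z)|[f](z))$. By (3.4),
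$$|V-\bar U(z)|\lesssim|V-U(x)|+\lambda^{-1/2}\langle\lambda(x-z)\rangle.$$
Convolving with the kernel of $a$ gives (3.7). For (3.8), replace $V$ by a flat state nearest to $U(x)$, where $b=b\Pi_{\rm w}$, and apply (3.7). ∎

For a block $f$ of frequency $\lambda\ge\lambda_0$ and an interval $I\subset[0,T]$, let
$$\mathcal M_I(f)=\int_I\!\int\big(|L_\lambda f|+H[f]\big)[f]_{\rm w}\,dx\,dt.$$
The *size* $\mathsf X(f)\geq0$ of $f$ is defined by
$$\mathsf X(f)^2=\|f\|_{L^\infty L^2}^2+\lambda^{-2\epsilon}\|L_\lambda f\|_{L^2L^2}^2+\mathcal M_{[0,T]}(f).\tag{3.9}$$
For $\lambda<\lambda_0$ we put $\mathsf X(f)=\|f\|_{L^\infty L^2}$.

## 4. Energy estimates for the wave part on time slices and across moving slabs

The goal of this section is to show that the wave part cannot linger near a line that moves with the transport velocity.

**Proposition 4.1 (Energy and flux estimates).** *Let $f$ be a block of frequency $\lambda\ge\lambda_0$, and let $I\subset[0,T]$ be an interval.*

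**(a)** *The total variation of $\|\operatorname{Op}(\chi S^{1/2}\Pi_{\rm w})f\|_{L^2}^2$ on $I$ is $\lesssim\mathcal M_I(f)$.*

**(b)** *In settings (II) and (III), let $R\ge\lambda^{-1}$, $x_0\in\mathbb R^n$, and $z=Z(V')$ with $V'$ near $K_1$. Then*
$$\int_I\!\int\Big\langle\frac{x-x_0-tz}R\Big\rangle^{-2}[f]_{\rm w}^2\,dx\,dt\lesssim R\,\mathcal M_I(f)+\Big(R+\frac{|I|}{R\lambda}+|I|\lambda^{\epsilon-1}\Big)\|f\|_{L^\infty L^2}^2.\tag{4.1}$$

### 4.1. A weighted energy identity

The matrix $\tilde A=S^{1/2}AS^{-1/2}$ is Hermitian and homogeneous of degree $1$. Put $\mathbf T=\lambda\operatorname{Op}(\chi_1\tilde A)$. Let $p=\vartheta S^{1/2}\Pi_\bullet$, where $\Pi_\bullet$ is one of $\Pi_{\rm w},\Pi_+,\Pi_-$, and $\vartheta(\eta)$ is a smooth cutoff supported in $\operatorname{supp}\chi$. Set $g=\operatorname{Op}(p)f$.

Since $pA=\tilde Ap$ and $p=p\Pi_{\rm w}$, Lemmas 3.4 and 3.5 give
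$$|\partial_tg+i\mathbf Tg|\lesssim\rho_\lambda*|L_\lambda f|+H[f],\qquad|g|\lesssim[f]_{\rm w},\qquad\mathbf T^*-\mathbf T=O(H).$$
Hence, for real $\phi(t,x)$ with $|\phi|\le2$,
$$\frac d{dt}\int\phi|g|^2dx=\operatorname{Re}\big((\partial_t\phi+i[\mathbf T,\phi])g,g\big)_{L^2}+O\Big(\int(|L_\lambda f|+H[f])[f]_{\rm w}\,dx\Big).\tag{4.2}$$

### 4.2. Proof of Proposition 4.1

Part (a) is (4.2) with $\phi=1$ and $p=\chi S^{1/2}\Pi_{\rm w}$.

For (b), let $e$ be a unit vector, and let $\tilde\Pi=S^{1/2}\Pi_\pm S^{-1/2}$, which is an orthogonal projection. By Euler's identity, the derivative $\partial_e\tilde A$ in the frequency variable equals $\tilde A(V,e)$ on the ray through $e$. By (3.1), the matrix
$$\pm\tilde\Pi(\partial_e\tilde A-e\cdot z)\tilde\Pi+I-\tilde\Pi$$
is therefore positive definite in a cone about $e$, uniformly in $V$ and $z$. Let $\Gamma$ be its positive square root. This step does not require the individual eigenvalues to be smooth.

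Write $\chi$ as a finite sum of cutoffs $\vartheta$, each supported in such a cone. For each $\vartheta$ and each sign, apply (4.2) with
$$\phi=\arctan\frac{e\cdot(x-x_0-tz)}R,\qquad h=\Big\langle\frac{e\cdot(x-x_0-tz)}R\Big\rangle^{-1}.$$
Then $\nabla\phi=R^{-1}h^2e$ and $\partial_t\phi=-R^{-1}h^2\,e\cdot z$. By Lemma 3.4(3), the first term on the right of (4.2) equals
$$R^{-1}\operatorname{Re}\Big(h^2\big(\operatorname{Op}(\partial_e(\chi_1\tilde A))-e\cdot z\big)g,g\Big)_{L^2}+O(\lambda^{-1}R^{-2}\|f\|_{L^2}^2).$$
At the level of symbols, $\pm p^*(\partial_e\tilde A-e\cdot z)p=(\Gamma p)^*(\Gamma p)$. We commute $h$ through the operators and use Lemma 3.4(2). The last display becomes
$$\pm R^{-1}\|h\operatorname{Op}(\Gamma p)f\|_{L^2}^2+R^{-1}O\big((R\lambda)^{-1}+\lambda^{\epsilon-1}\big)\|f\|_{L^2}^2.$$
Integrating over $I$, we bound $\int_I\|h\operatorname{Op}(\Gamma p)f\|_{L^2}^2dt$ by the right side of (4.1).

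Finally, $\chi\Pi_{\rm w}$ is the sum, over $\vartheta$ and the signs, of $S^{-1/2}\Gamma^{-1}\cdot\Gamma p$. By Lemma 3.4(2),
$$[f]_{\rm w}\lesssim\sum\rho_\lambda*|\operatorname{Op}(\Gamma p)f|+\lambda^{-1/2}[f].$$
The weight in (4.1) is at most $h^2$. Since $R\ge\lambda^{-1}$, convolution with $\rho_\lambda$ increases it by at most a constant factor. This proves (4.1). ∎

## 5. Strichartz estimates for the wave part and bilinear estimates

In this section we gain a factor $\nu^{-\epsilon}$ over Bernstein's inequality whenever a wave factor is present.

**Proposition 5.1 (Strichartz and bilinear estimates).** *Let $f$ and $g$ be blocks of frequencies $\nu\le\lambda$, respectively. Then*
$$\big\|[f]_{\rm w}+\varkappa(U)[f]\big\|_{L^2L^\infty}\lesssim\nu^{n/2-\epsilon}\mathsf X(f),\tag{5.1}$$
$$\big\|[f]\,[g]_{\rm w}\big\|_{L^2L^2}\lesssim\nu^{n/2-\epsilon}\mathsf X(f)\mathsf X(g).\tag{5.2}$$
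*The estimate (5.1) uses only the first two terms in (3.9).*

**Corollary 5.2 (Trilinear estimate).** *For blocks $f_1,f_2,f_3$ of frequencies $\lambda_1,\lambda_2,\lambda_3$, in any order,*
$$\int_0^T\!\!\int\big([f_1]_{\rm w}+\varkappa(U)[f_1]\big)[f_2][f_3]\,dx\,dt\lesssim T^{1/2}(\min_i\lambda_i)^{n/2-\epsilon}\prod_i\mathsf X(f_i).$$

*Proof.* For the term with $\varkappa$, apply (5.1) to the block of lowest frequency. For the other term, use (5.1) if $f_1$ has the lowest frequency. If it does not, apply (5.2) to the block of lowest frequency and $f_1$. ∎

For $\nu<\lambda_0$, Proposition 5.1 follows from Bernstein's inequality. We assume $\nu\ge\lambda_0$ from now on, and $\bar U$ refers to the frequency $\nu$.

### 5.1. Partition of spacetime and freezing of the coefficients

Set
$$r=\nu^{-(1+\epsilon)/2},\qquad R=r\nu^{-2\epsilon}.$$
Our choice of $\epsilon$ gives
$$r\nu^\epsilon=(r\nu)^{-1},\qquad(r\nu)^{-1/d}\le\nu^{-2\epsilon},\qquad R\nu\ge\nu^{2\epsilon}.\tag{5.3}$$
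If $\varkappa\not\equiv0$, it also gives $(\nu^{-2\epsilon q}r\nu)^{-1/N}\le\nu^{-2\epsilon}$.

Divide $[0,T]$ into at most $2/r$ intervals $I$ of length at most $r$, and divide $\mathbb R^n$ into cubes $Q$ of side $r$. Fix $I$, with left endpoint $t_I$. Let $V_Q$ be the value of $\bar U$ at time $t_I$ at the center of $Q$. Then $|\bar U-V_Q|\lesssim(r\nu)^{-1}$ on $I\times3Q$.

Let $\zeta_Q$ be a cutoff at scale $r$, equal to $1$ on $2Q$ and supported in $3Q$. Put $f_Q=\chi(D/\nu)(\zeta_Qf)$. By the decay of the kernels, on $I\times Q$ we have
$$|f-f_Q|+|\operatorname{Op}(\chi\Pi_{\rm w})f-\Pi_{\rm w}(V_Q,D)f_Q|\lesssim\nu^{n/2}(r\nu)^{-1}\|f\|_{L^2}.\tag{5.4}$$
Moreover, $(\partial_t+A^j(V_Q)\partial_j)f_Q=F_Q$, where
$$F_Q=\chi(D/\nu)\Big\{\zeta_QL_\nu f+\zeta_Q\big(A^j(V_Q)-A^j(\bar U)\big)\partial_jf+A^j(V_Q)(\partial_j\zeta_Q)f\Big\}.$$
Thus $\sum_Q\|F_Q\|_{L^2}^2\lesssim\|L_\nu f\|_{L^2}^2+r^{-2}\|f\|_{L^2}^2$. Since $r\nu^{2\epsilon}\le1$, the numbers $\mathsf a_Q=\|f_Q(t_I)\|_{L^2}+\int_I\|F_Q\|_{L^2}dt$ satisfy
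$$\sum_Q\mathsf a_Q^2\lesssim\mathsf X(f)^2.\tag{5.5}$$
Call $Q$ *near* if $\varkappa(V_Q)<\nu^{-2\epsilon}$, and *far* otherwise.

### 5.2. Proof of (5.1)

Let $\mathcal U(t)=e^{-itA(V_Q,D)}\Pi_{\rm w}(V_Q,D)\chi_1(D/\nu)$. Because $SA$ is Hermitian, $\mathcal U(t)S^{-1}\mathcal U(t')^*$ has symbol $e^{-i(t-t')A}\Pi_{\rm w}S^{-1}\chi_1^2$. Lemma 3.2, scaling and the $TT^*$ argument show that the squared norm of $\mathcal U:L^2\to L^2(I;L^\infty)$ is
$$\lesssim\nu^n\int_{-r}^r|\nu t|^{-1/d}dt\lesssim r\nu^{n-2\epsilon}.$$
Duhamel's formula and Minkowski's inequality then give
$$\|\Pi_{\rm w}(V_Q,D)f_Q\|_{L^2(I;L^\infty)}^2\lesssim r\nu^{n-2\epsilon}\mathsf a_Q^2.$$
For far cubes, the second part of Lemma 3.2 gives the same bound for $f_Q$ itself. Define, for $t\in I$,
$$\Psi(t)=\sup_Q\|\Pi_{\rm w}(V_Q,D)f_Q\|_{L^\infty}+\sup_{Q\text{ far}}\|f_Q\|_{L^\infty}+\nu^{n/2-\epsilon}\|f\|_{L^2}.$$
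Summing over $Q$ with (5.5), and then over $I$, we obtain
$$\|\Psi\|_{L^2(0,T)}\lesssim\nu^{n/2-\epsilon}\mathsf X(f).\tag{5.6}$$

By (5.4), $[f]_{\rm w}\lesssim\Psi$. We also have $\varkappa(\bar U)|f|\lesssim\Psi$. On far cubes this follows from (5.4). On near cubes it follows from $\varkappa(\bar U)\lesssim\nu^{-2\epsilon}$ and Bernstein's inequality. Since $\varkappa$ is Lipschitz, (3.4) now gives $\varkappa(U)[f]\lesssim\Psi$. This proves (5.1).

### 5.3. Proof of (5.2)

By (5.4), on $I\times\mathbb R^n$,
$$|f|\lesssim\Psi+\sum_{Q\text{ near}}1_Q\,|\Pi(V_Q,D)f_Q|.\tag{5.7}$$
The contribution of $\Psi$ to (5.2) is acceptable by (5.6). This finishes the proof in setting (I).

Otherwise, let $Q$ be near and let $z=Z(V_Q)$. The propagator $e^{-itA(V_Q,D)}\Pi(V_Q,D)\chi_1(D/\nu)$ has kernel $k_t(x-tz)$, where
$$\hat k_t=e^{-it\tau'(V_Q,\xi)}\Pi(V_Q,\xi)\chi_1(\xi/\nu).$$
For $|t|\le r$ we have $|\nabla_\xi\hat k_t|\lesssim r\varkappa(V_Q)+\nu^{-1}\lesssim R$. Plancherel's theorem gives $\|\langle x/R\rangle k_t\|_{L^2}\lesssim\nu^{n/2}$. Hence, for any $F\in L^2$,
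$$|(k_t*F)(x-tz)|^2\lesssim\nu^n\int\Big\langle\frac{x-y-tz}R\Big\rangle^{-2}|F(y)|^2dy.$$

Let $\Lambda_I$ be the right side of (4.1) for the block $g$. It does not depend on $x_0$ or $z$. The last inequality, (4.1), Duhamel's formula and Minkowski's inequality give, for every $h\in\mathbb R^n$,
$$\big\|(\Pi(V_Q,D)f_Q)(t,x-h)\,[g]_{\rm w}(t,x)\big\|_{L^2(I\times\mathbb R^n)}^2\lesssim\nu^n\mathsf a_Q^2\Lambda_I.$$
By (5.3) and $\lambda\geq\nu$,
$$\sum_I\Lambda_I\lesssim\Big(\frac Rr+\frac1{R\nu}+\nu^{\epsilon-1}\Big)\mathsf X(g)^2\lesssim\nu^{-2\epsilon}\mathsf X(g)^2.$$
We sum over the disjoint cubes with (5.5), and then over $I$. This yields (5.2) with $|f(t,x-h)|$ in place of $[f]$, uniformly in $h$. Integrating against $\rho_\nu(h)\,dh$ completes the proof. ∎

## 6. The transport part and frequency-localized estimates for the linearized equation

Let $u\in C^1([0,T];H^\infty)$ solve the linearized equation
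$$\partial_tu+A^j(U)\partial_ju+dA^j(U)[u]\,\partial_jU=0.\tag{6.1}$$
Each $\partial_iU$ is such a solution. Put
$$X_\lambda=\mathsf X(u_\lambda),\qquad Y_\mu=\sum_i\mathsf X(\partial_iU_\mu)+\mu^\epsilon\sup_t\mathsf r_\mu(t).$$
The symbol $\sum^*$ denotes the sum over those $(\mu,\nu)$ for which the two largest of $\lambda,\mu,\nu$ are comparable, up to an absolute constant. We abbreviate $\mathfrak m=\min\{\lambda,\mu,\nu\}$. The main result of this section is the following.

**Proposition 6.1 (Frequency-localized energy estimate).** *We have*
$$X_\lambda\le C_0\|u_\lambda(0)\|_{L^2}+CT^{1/2}B_\lambda,$$
*where*
$$B_\lambda=X_\lambda+1_{\lambda<\lambda_0}\|X\|_{\ell^2}+\sum\nolimits^*\mathfrak m^{n/2-\epsilon}Y_\mu X_\nu.$$

### 6.1. The source terms

Let $\lambda\ge\lambda_0$, and let $a$ be either the identity matrix $I$ or $\Pi$. Let $k^a_V$ be the kernel of $a(V,D)P_\lambda$. With $V=\bar U(t,x)$, define
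$$G^a(x)=\int k^a_V(x-y)\Big\{\big(A^j(U)-A^j(V)\big)\partial_ju+dA^j(U)[u]\partial_jU\Big\}(y)\,dy.$$
By (6.1), $G^I=-L_\lambda u_\lambda$.

**Lemma 6.2 (Pointwise bounds for the source terms).** *There is a function $E\geq0$ with*
$$\|E\|_{L^2}\lesssim\|u_\lambda\|_{L^2}+\sum\nolimits^*\mathfrak m^{n/2}\mathsf r_\mu\|u_\nu\|_{L^2},\qquad\|E\|_{L^\infty}\lesssim\|u_\lambda\|_{L^\infty}+\sum\nolimits^*\mu^{2\epsilon-1}\|u_\nu\|_{L^\infty},\tag{6.2}$$
*such that*
$$|G^I|+|G^\Pi|\lesssim E+\sum\nolimits^*\rho_\lambda*\big([\nabla U_\mu][u_\nu]\big).\tag{6.3}$$
*Under the null condition, we have the better bound*
$$|G^\Pi|\lesssim E+\sum\nolimits^*\rho_\lambda*\Big([\nabla U_\mu]_{\rm w}[u_\nu]+[\nabla U_\mu][u_\nu]_{\rm w}+\big(\varkappa(U)+\lambda^{-1/2}\big)[\nabla U_\mu][u_\nu]\Big).\tag{6.4}$$

*Proof.* **Step 1: decomposition.** Let $A^j_\mu=P_\mu(A^j(U)-A^j(V_\infty))$. Let $\iota_\mu=1$ if $\mu\le\lambda/16$, and $\iota_\mu=0$ otherwise. By (3.4),
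$$A^j(U(y))-A^j(V)=\sum_\mu\big(A^j_\mu(y)-\iota_\mu A^j_\mu(x)\big)+O(\lambda^{2\epsilon-2}).$$
The error does not depend on $y$, so it contributes $O([u_\lambda])$ to $G^a$. We decompose the matrix $dA^j(U)[\,\cdot\,]\partial_jU$ into frequencies $\mu$ as well, and $u$ into frequencies $\nu$. By the Fourier supports, only the pairs in $\sum^*$ contribute. In particular, $\nu\sim\lambda$ if $\iota_\mu=1$, and $\nu\lesssim\mu$ if $\iota_\mu=0$.

**Step 2: paralinearization.** If $\iota_\mu=1$, write $A^j_\mu(y)-A^j_\mu(x)$ as the integral of $\nabla A^j_\mu$ over the segment from $x$ to $y$. The resulting factor $|x-y|$ compensates for the derivative on $u_\nu$. Lemma 3.3 allows the following replacements:

- $\nabla A^j_\mu$ by $dA^j(U)[\nabla U_\mu]$, if $\iota_\mu=1$;
- $A^j_\mu$ by $dA^j(U)[U_\mu]$, if $\iota_\mu=0$;
- $P_\mu(dA^j(U)[\,\cdot\,]\partial_jU)$ by $dA^j(U)[\,\cdot\,]\partial_jU_\mu$, in both cases.

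We put the remainders $\mathcal R$ into $E$. If $\iota_\mu=1$, their contribution is $\lesssim\|\mathcal R\|_{L^\infty}\,\rho_\lambda*[u_\nu]$. If $\iota_\mu=0$, it is $\lesssim\rho_\lambda*(|\mathcal R|[u_\nu])$. Young's and Bernstein's inequalities give (6.2).

The main terms are $\lesssim\rho_\lambda*([\nabla U_\mu][u_\nu])$. For $\iota_\mu=1$ this uses temperedness along the segment. For $\iota_\mu=0$ it uses $|U_\mu|\lesssim\mu^{-1}[\nabla U_\mu]$ and $\nu\lesssim\mu$. This proves (6.3).

**Step 3: the null condition.** Let $a=\Pi$. We may assume $\mu,\nu\ge\lambda_0$, since otherwise (6.4) is no stronger than (6.3) for that pair. Fix $x$, and let $V'$ be a flat state nearest to $U(x)$. In the main term, replace $k^\Pi_V$ by $k^\Pi_{V'}$, and replace every $dA^j(U(\cdot))$ by $dA^j(V')$. By (3.4), the error carries an additional factor
$$\lesssim\varkappa(U(y))+\lambda^{-1/2}\langle\lambda(x-y)\rangle,\tag{6.5}$$
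so it is acceptable. What remains is the value at $x$ of
$$\Pi(V',D)P_\lambda\Big\{dA^j(V')\big[U_\mu-\iota_\mu U_\mu(x)\big]\partial_ju_\nu+dA^j(V')[u_\nu]\,\partial_jU_\mu\Big\}.$$
Split both $U_\mu$ and $u_\nu$ using $I=\Pi(V',D)+\Pi_{\rm w}(V',D)$. The term in which both are transport waves vanishes by (3.2).

Every other term contains a factor $\Pi_{\rm w}(V',D)U_\mu$ or $\Pi_{\rm w}(V',D)u_\nu$. We estimate these terms as in Step 2, applying (3.7) to that factor. Here $U_\mu$ is recovered from $\nabla U_\mu$ by a scalar multiplier. Since $|V'-U(y)|$ is bounded by (6.5), we obtain (6.4). ∎

### 6.2. The equation for the transport part

In settings (II) and (III), define the modified variable
$$\mathcal C_\lambda=\operatorname{Op}(\chi\Pi)u_\lambda.$$
Using (6.1) and $\Pi A=(Z\cdot\xi+\tau')\Pi$, we compute
$$\big(\partial_t+Z(\bar U)\cdot\nabla\big)\mathcal C_\lambda=\operatorname{Op}\big(\chi\,d\Pi[\partial_t\bar U+Z(\bar U)\cdot\nabla\bar U]\big)u_\lambda-i\lambda\operatorname{Op}(\chi\tau'\Pi)u_\lambda-G^\Pi.\tag{6.6}$$
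In the first term on the right, the vector in brackets is evaluated at $(t,x)$.

**Lemma 6.3 (Energy inequality for the transport part).** *Under the null condition,*
$$\Big|\frac d{dt}\|\mathcal C_\lambda\|_{L^2}^2\Big|\lesssim\int\big(H_{\rm w}[u_\lambda]+|G^\Pi|\big)[u_\lambda]\,dx.$$

*Proof.* We pair (6.6) with $\mathcal C_\lambda$ and use $|\mathcal C_\lambda|\lesssim[u_\lambda]$. Apart from $G^\Pi$, there are three terms. In each we apply (3.8) to the blocks $\partial_iU_\mu$; for $\mu<\lambda_0$ the resulting bounds are trivial.

First, integration by parts produces $\operatorname{div}Z(\bar U)=\sum_\mu dZ^j(\bar U)[\partial_jU_\mu]$. By Lemma 3.1 and (3.8), this is $O(H_{\rm w})$.

Second, by (3.4) and (3.6),
$$\partial_t\bar U+Z(\bar U)\cdot\nabla\bar U=\sum_{\mu\le\lambda/16}\big(Z^j(\bar U)-A^j(\bar U)\big)\partial_jU_\mu+O(1).$$
At flat states, the symbol $Z\cdot\eta-A(V,\eta)$ annihilates $\operatorname{Ran}\Pi(V,\eta)$. So this expression is also $O(H_{\rm w})$.

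Third, let $\mathbf T'=\lambda\operatorname{Op}(\chi_1\tau')$. Since $\tau'$ vanishes at flat states, Lemma 3.4(2) gives
$$\lambda\operatorname{Op}(\chi\tau'\Pi)u_\lambda=\mathbf T'\mathcal C_\lambda+O(H_{\rm w}[u_\lambda]).$$
Only $\mathbf T'-\mathbf T'^*$ contributes to the real part of $(i\mathbf T'\mathcal C_\lambda,\mathcal C_\lambda)_{L^2}$. Let $k(V,\cdot)$ be the kernel associated with the real symbol $\chi_1\tau'$. The kernel of $\mathbf T'-\mathbf T'^*$ is
$$\lambda\int_0^1d_Vk\big(\bar U(y_\theta),x-y\big)\big[(x-y)\cdot\nabla\bar U(y_\theta)\big]d\theta,\qquad y_\theta=y+\theta(x-y).$$
At a flat state, $d\tau'$ and all its frequency derivatives vanish on $E_V$, by Lemma 3.1. Applying (3.8) at $y_\theta$, we obtain $\mathbf T'-\mathbf T'^*=O(H_{\rm w})$. ∎

### 6.3. Proof of Proposition 6.1

Suppose first that $\lambda<\lambda_0$. Write $A^j(U)\partial_ju=\partial_j(A^j(U)u)-(\partial_jA^j(U))u$. Bernstein's inequality gives
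$$\|\partial_tu_\lambda\|_{L^2}\lesssim(1+\|\nabla U\|_{L^2})\|u\|_{L^2}\lesssim\|X\|_{\ell^2},$$
which suffices.

Now let $\lambda\ge\lambda_0$. By (6.2), (6.3) and Bernstein's inequality,
$$\|E\|_{L^\infty L^2}+\lambda^{-\epsilon}\|L_\lambda u_\lambda\|_{L^\infty L^2}\lesssim B_\lambda.$$
Every cubic term in $\mathcal M_{[0,T]}(u_\lambda)$ contains the factor $[u_\lambda]_{\rm w}$. We use (6.3), move $\rho_\lambda$ onto that factor, and apply Corollary 5.2. This gives
$$\mathcal M_{[0,T]}(u_\lambda)\lesssim T^{1/2}X_\lambda B_\lambda.$$
In the same way, (6.4), the inequality $\lambda^{-1/2}[u_\lambda]\le[u_\lambda]_{\rm w}$, and Corollary 5.2 give
$$\int_0^T\!\!\int\big(H_{\rm w}[u_\lambda]+|G^\Pi|\big)[u_\lambda]\,dx\,dt\lesssim T^{1/2}X_\lambda B_\lambda.$$

Consider the energy
$$\mathcal E_\lambda=\|\mathcal C_\lambda\|_{L^2}^2+\|\operatorname{Op}(\chi S^{1/2}\Pi_{\rm w})u_\lambda\|_{L^2}^2,$$
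with $\mathcal C_\lambda=0$ in setting (I). By Lemma 3.4, if $\lambda_0$ is large then $\mathcal E_\lambda$ is equivalent to $\|u_\lambda\|_{L^2}^2$, with constants that depend only on $K_1$. Proposition 4.1(a) and Lemma 6.3 control the variation of $\mathcal E_\lambda$. Altogether,
$$X_\lambda^2\le C_0\|u_\lambda(0)\|_{L^2}^2+CT^{1/2}X_\lambda B_\lambda+CTB_\lambda^2,$$
and the proposition follows. ∎

## 7. Closing the bootstrap and the proof of Theorem 1.2(b) and (c)

### 7.1. Summation over frequencies

Write $\|X\|_*=\sum_\lambda\lambda^{n/2-\epsilon}X_\lambda$. Let $\omega_\lambda\geq1$ be nondecreasing, with $\omega_{2\lambda}\lesssim\omega_\lambda$. Then
$$\|\omega B\|_{\ell^2}\lesssim(1+\|Y\|_*)\|\omega X\|_{\ell^2}+\|X\|_*\|\omega Y\|_{\ell^2},\qquad\|B\|_{\ell^2}\lesssim(1+\|Y\|_*)\|X\|_{\ell^2}.\tag{7.1}$$
Indeed, the terms with $\mu\lesssim\nu\sim\lambda$ are bounded directly. The terms with $\lambda\lesssim\mu\sim\nu$ carry the summable factor $(\lambda/\mu)^{n/2-\epsilon}$. The terms with $\nu\lesssim\mu\sim\lambda$ give $\|X\|_*\|\omega Y\|_{\ell^2}$ in the first estimate. In the second they are handled by $\sum_{\nu\lesssim\mu}\nu^{n/2-\epsilon}X_\nu\lesssim\mu^{n/2-\epsilon}\|X\|_{\ell^2}$.

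### 7.2. A priori estimates for smooth solutions

Apply Proposition 6.1 to each $u=\partial_iU$, and let $X_\lambda$ now denote the sum over $i$. Put $\mathcal X=\|\lambda^{s-1}X_\lambda\|_{\ell^2}$. Since $s>\frac n2+1-\epsilon$, we have $\|X\|_*+\|Y\|_*\lesssim1+\mathcal X$.

Take $\omega_\lambda=\lambda^{\sigma-1}\beta_\lambda$, where $\sigma\in\{s,n+2\}$, $\beta_1=1$, and $\beta_\lambda\le\beta_{2\lambda}\le\sqrt2\,\beta_\lambda$. By (3.5) and $2\epsilon<\frac12$,
$$\|\omega Y\|_{\ell^2}\lesssim\|\omega X\|_{\ell^2}+\|U-V_\infty\|_{L^\infty H^\sigma}\lesssim1+\|\omega X\|_{\ell^2}.$$
Consequently,
$$\|\omega X\|_{\ell^2}\le C_0\big\|\omega_\lambda\|\nabla U_\lambda(0)\|_{L^2}\big\|_{\ell^2}+CT^{1/2}(1+\mathcal X)(1+\|\omega X\|_{\ell^2}).\tag{7.2}$$
Because $U$ is smooth, these quantities are finite and continuous in $T$.

Let $K$ and $M$ be as in Definition 1.3, and let $K_1\subset\mathcal N$ be a compact neighborhood of $K$. For $\omega_\lambda=\lambda^{s-1}$, the first term on the right of (7.2) is at most some $M_2=M_2(K_1,M)\geq1$. Choose $M_1$ so large that the bounds $\mathcal X\le2M_2$ and $\|U-V_\infty\|_{L^\infty L^2}\le M+1$ imply $\|U-V_\infty\|_{L^\infty H^s}\le M_1/2$. This is possible because $C_0$ does not depend on $M_1$.

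Suppose that (3.3) and $\mathcal X\le2M_2$ hold on $[0,T]$. If $T$ is small in terms of $K_1$ and $M$, then (7.2) gives $\mathcal X\le\frac32M_2$. The equation gives $\|U(t)-U_0\|_{L^2}\lesssim T$. By interpolation with (3.3), $\|U(t)-U_0\|_{L^\infty}$ is small as well. Thus all the assumptions are strictly improved.

After decreasing $T$, (7.2) also gives
$$\|\omega X\|_{\ell^2}\lesssim1+\big\|\omega_\lambda\|\nabla U_\lambda(0)\|_{L^2}\big\|_{\ell^2}\tag{7.3}$$
for all the weights above. The case $\sigma=n+2$ and the classical continuation criterion show that the solution exists up to a time $T=T(K,M)$. This proves the first estimate in (1.3).

### 7.3. Lipschitz dependence

We now know that $\|Y\|_*\lesssim1$. After decreasing $T$ again, Proposition 6.1 and the second estimate in (7.1) give
$$\|u\|_{L^\infty L^2}\lesssim\|u(0)\|_{L^2}$$
for every smooth solution of (6.1).

Let $U_0$ and $U_0'$ be as in Definition 1.3. If $\|U_0-U_0'\|_{L^2}$ is small, the two data are uniformly close. The segment joining them then takes values in a fixed compact subset of $\mathcal N$. We differentiate the corresponding family of solutions with respect to the parameter of the segment and apply the linearized estimate. This gives the second estimate in (1.3). If $\|U_0-U_0'\|_{L^2}$ is not small, the second estimate follows from the first. Hence (1.1) is well posed in the sense of Definition 1.3.

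### 7.4. Existence, continuous dependence, and uniqueness for rough data

Let $U_0\in V_\infty+H^s$. By (1.3), the solutions with data $P_{\le\lambda}U_0$ converge in $C([0,T];L^2)$ as $\lambda\to\infty$.

For any precompact set of data in $V_\infty+H^s$, there is a weight $\beta_\lambda\to\infty$ as above for which the right side of (7.3), with $\sigma=s$, is uniformly bounded. The high-frequency tails of the corresponding solutions are therefore uniformly small in $H^s$. So the convergence holds in $C([0,T];H^s)$, and the limit solves (1.1). The same argument, applied to a convergent sequence of data and their regularizations, proves continuous dependence.

For uniqueness we use the following standard formula; compare [Br].

**Lemma 7.1 (Error formula).** *Suppose that the flow $\Phi_t$ of (1.1), for $0\le t\le t_1$, is defined and $C$-Lipschitz in $L^2$ on a set $\mathcal D\subset V_\infty+H^\infty$ that is relatively open in the $H^s$ topology. If $W:[0,t_1]\to\mathcal D$ is a $C^1$ curve in $V_\infty+H^\infty$, then*
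$$\|W(t_1)-\Phi_{t_1}W(0)\|_{L^2}\le C\int_0^{t_1}\|\partial_tW+A^j(W)\partial_jW\|_{L^2}\,dt.$$

*Proof.* The curve $t\mapsto\Phi_{t_1-t}W(t)$ is continuous in $L^2$. For small $h>0$, its increment on $[t,t+h]$ has norm at most $C\|W(t+h)-\Phi_hW(t)\|_{L^2}$. This equals $Ch\|\partial_tW+A^j(W)\partial_jW\|_{L^2}+o(h)$. ∎

Let $U\in L^\infty(V_\infty+H^s)$ be any solution with values in a compact subset of $\mathcal N$. Then $\partial_tU\in L^\infty L^2$. By interpolation, $U-V_\infty$ is continuous in $H^1\cap L^\infty$, and so $\partial_tU$ is continuous in $L^2$. Hence the error with which $W=P_{\le\lambda}U$ solves (1.1) tends to $0$ in $L^\infty L^2$.

Lemma 7.1 now gives $U(t)=\lim_{\lambda\to\infty}\Phi_tP_{\le\lambda}U(0)$ on a time interval whose length depends only on the bounds for $U$. Iterating proves uniqueness. This completes the proof of Theorem 1.2(b) and (c). ∎

## 8. Necessity of the null condition

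In this section we prove Theorem 1.2(a). Assume well-posedness in $H^s$ on $\mathcal N$, with $\frac n2<s<\frac n2+1$. Let $Z$ be a transport velocity at $V\in\mathcal N$. By passing to a moving frame, we may assume $Z=0$. Write
$$\mathcal A=A^j(V)\partial_j,\qquad\Pi=\Pi_{V,0},\qquad\mathcal Q(f)=dA^j(V)[f]\partial_jf.$$
The multiplier $\Pi$ preserves real functions. It projects onto $\ker\mathcal A$, and its kernel in $L^2$ is the closure of $\mathcal AH^\infty$.

### 8.1. Rescaling

There is an $\eta>0$ such that (1.3) applies to all smooth data with $\|U_0-V\|_{H^s}\le\eta$. The map $(t,x)\mapsto(-t,-x)$ preserves (1.1), so (1.3) holds for $|t|\le T$.

Substitute $U=V+\delta W(\delta t/\ell,x/\ell)$. In terms of the slow time $\theta=\delta t/\ell$, the equation becomes
$$\partial_\theta W+\delta^{-1}A^j(V+\delta W)\partial_jW=0.\tag{8.1}$$
Denote its flow by $\Phi_\theta^\delta$.

Given $b>0$, define $\ell$ by $\delta\ell^{n/2-s}b=\eta$. Since $0<s-\frac n2<1$, we have $\ell\to0$ and $\delta/\ell\to\infty$ as $\delta\to0$. Rescaling (1.3) yields the following statement.

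**(∗)** *Let $b,\Theta>0$, and let $\delta$ be small. For $|\theta|\le\Theta$, the flow $\Phi^\delta_\theta$ is defined on the smooth functions with $\|W\|_{H^s}\le b$. On this set it is $C$-Lipschitz in $L^2$, and $\|\Phi_\theta^\delta W\|_{\dot H^s}\le Cb/\eta$. The constant $C$ does not depend on $b$, $\Theta$ or $\delta$.*

### 8.2. Global solutions of the limit system

A *slow solution* is a function $w\in L^\infty(\mathbb R;H^s)$ such that
$$\mathcal Aw=0,\qquad\partial_\theta w+\Pi\mathcal Q(w)=0.$$
By the equation and interpolation, it belongs to $C(\mathbb R;H^1\cap L^\infty)\cap C^1(\mathbb R;L^2)$.

**Lemma 8.1 (Existence).** *Every real transport wave $f$ is the initial value of a slow solution.*

*Proof.* Let $W^\delta(\theta)=\Phi_\theta^\delta f$, and apply (∗) with $b=1+\|f\|_{H^s}$. Comparison with the zero solution bounds $W^\delta$ in $L^2$, and hence in $H^s$. Comparison with small time translates gives
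$$\|\partial_\theta W^\delta(\theta)\|_{L^2}\le C\|\partial_\theta W^\delta(0)\|_{L^2}\lesssim1,$$
where we used $\mathcal Af=0$. These bounds do not depend on $\Theta$.

A subsequence therefore converges in $H^1_{loc}\cap L^\infty_{loc}$, locally uniformly in $\theta$, to some $w\in L^\infty(\mathbb R;H^s)$ with $w(0)=f$. The terms $\delta^{-1}(A^j(V+\delta W^\delta)-A^j(V))\partial_jW^\delta$ are bounded in $L^2$ and converge weakly to $\mathcal Q(w)$. Multiplying (8.1) by $\delta$ and passing to the limit gives $\mathcal Aw=0$. Applying $\Pi$ to (8.1) and passing to the limit gives the evolution equation. ∎

**Lemma 8.2 (Uniform stability).** *Any two slow solutions satisfy, for all $\theta_0,\theta_1\in\mathbb R$,*
$$\|w(\theta_1)-w'(\theta_1)\|_{L^2}\le C\|w(\theta_0)-w'(\theta_0)\|_{L^2}.$$

*Proof.* Let $J$ be the interval between $\theta_0$ and $\theta_1$, and let $\gamma>0$. The curve $(I-\Pi)\mathcal Q(w)$ is continuous, with values in the closure of $\mathcal AH^\infty$. Using a partition of unity on $J$, choose $g\in C^1(J;H^\infty)$ with
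$$\sup_J\|(I-\Pi)\mathcal Q(w)+\mathcal Ag\|_{L^2}\le\gamma.$$
Set $W=P_{\le\lambda}w+\delta g$. Since $\mathcal AP_{\le\lambda}w=0$, the left side of (8.1) equals
$$-P_{\le\lambda}\Pi\mathcal Q(w)+\mathcal Q(P_{\le\lambda}w)+\mathcal Ag+O(\delta).$$
Take first $\lambda$ large and then $\delta$ small. The $L^2$ norm of this expression is then at most $2\gamma$ on $J$, and $\sup_J\|W-w\|_{L^2}\le\gamma$. Construct $W'$ from $w'$ in the same way, with the same $\delta$.

For a suitable $b$ and small $\delta$, both curves lie in the interior of the set in (∗). Lemma 7.1, applied to (8.1) in the appropriate time direction, gives
$$\|W(\theta_1)-\Phi^\delta_{\theta_1-\theta_0}W(\theta_0)\|_{L^2}\le2C|J|\gamma,$$
and likewise for $W'$. Now use the Lipschitz bound in (∗) and let $\gamma\to0$. ∎

### 8.3. Proof of Theorem 1.2(a)

Let $f$ be a real transport wave, and let $w$ be a slow solution with $w(0)=f$. The limit system is quadratic, so $a\,w(a\theta)$ is a slow solution for every $a>0$. Apply Lemma 8.2 to this solution and $w$, divide by $|a-1|$, and let $a\to1$. We obtain
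$$\|w(\theta)+\theta\,\partial_\theta w(\theta)\|_{L^2}\le C\|f\|_{L^2}.$$
Since $w$ is bounded in $L^2$, it follows that $\|\partial_\theta w(\theta)\|_{L^2}=O(1/\theta)$ as $\theta\to\infty$.

Next apply Lemma 8.2 to $w$ and $w(\cdot+h)$, from time $\theta$ back to time $0$. Dividing by $h$ and letting $h\to0$, we find
$$\|\Pi\mathcal Q(f)\|_{L^2}=\|\partial_\theta w(0)\|_{L^2}\le C\|\partial_\theta w(\theta)\|_{L^2}.$$
Letting $\theta\to\infty$ gives $\Pi\mathcal Q(f)=0$, which is (1.2). ∎

## 9. Hölder estimates for the transport part

We now prove Theorem 1.5. Every state is flat, so $\tau'=0$ and $\varkappa=0$. Lemmas 3.2–3.5, Proposition 4.1(a), and the formulas (5.1), (6.2), (6.3) and (6.6) use neither the null condition nor (3.1). They therefore remain available.

We may decrease $\alpha$ so that $\alpha<s-(\frac n2+1-\epsilon)$. Assume (3.3), take $u=\partial_iU$, and set
$$\mathsf n(t)=1+\sup_\lambda\lambda^\alpha\|\nabla U_\lambda(t)\|_{L^\infty}.$$
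Then $H\lesssim\mathsf n$.

### 9.1. Improvement of the pointwise bounds

By (6.2), (6.3) and Bernstein's inequality, $\|L_\lambda u_\lambda\|_{L^2}\lesssim\lambda^{\epsilon+1-s}$. So (5.1) gives
$$\|[u_\lambda]_{\rm w}\|_{L^2L^\infty}\lesssim\lambda^{n/2+1-\epsilon-s}.$$
This remains summable after multiplication by $\lambda^\alpha$.

Again by (6.2) and (6.3), the right side of (6.6) is $O(\lambda^{-\alpha}\mathsf n^2)$ in $L^\infty$. At $t=0$, (3.4) gives $|\mathcal C_\lambda|\lesssim\lambda^{-\alpha}(1+D_\alpha)$. Integrating (6.6) along the flow of $Z(\bar U)$, we obtain
$$\lambda^\alpha\|\mathcal C_\lambda(t)\|_{L^\infty}\lesssim1+D_\alpha+\|\mathsf n\|_{L^2(0,T)}^2.$$
For $\lambda\geq\lambda_0$ we have $|u_\lambda|\lesssim|\mathcal C_\lambda|+[u_\lambda]_{\rm w}$, and the lower frequencies are bounded by (3.3). Therefore
$$\|\mathsf n\|_{L^2(0,T)}\lesssim1+T^{1/2}\big(D_\alpha+\|\mathsf n\|_{L^2(0,T)}^2\big).$$
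By continuity in $T$, we conclude that $\|\mathsf n\|_{L^2(0,T)}\lesssim1$ if $T$ is small in terms of $K_1$, $M_1$ and $D_\alpha$.

### 9.2. Proof of Theorem 1.5

For $\lambda\geq\lambda_0$, Proposition 4.1(a) and (6.6) give
$$\Big|\frac d{dt}\mathcal E_\lambda\Big|\lesssim\big(\mathsf n\|u_\lambda\|_{L^2}+\|G^I\|_{L^2}+\|G^\Pi\|_{L^2}\big)\|u_\lambda\|_{L^2}.$$
In (6.3), place the factor of lower frequency in $L^\infty$. In (6.2), use (3.5) with exponent $s$ if $\mu\le\nu$, and with exponent $\sigma$ otherwise. For $\sigma\in\{s,n+2\}$, this gives
$$\big\|\lambda^{\sigma-1}(\|G^I\|_{L^2}+\|G^\Pi\|_{L^2})\big\|_{\ell^2}\lesssim\mathsf n\,\|U-V_\infty\|_{H^\sigma}.$$
The frequencies below $\lambda_0$ are controlled by $\|\partial_tU\|_{L^2}\lesssim\|\nabla U\|_{L^2}$. Hence
$$\|U(t)-V_\infty\|_{H^\sigma}^2\le C_0\|U_0-V_\infty\|_{H^\sigma}^2+C\int_0^t\mathsf n\,\|U-V_\infty\|_{H^\sigma}^2\,dt'.$$

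Since $\int_0^T\mathsf n\,dt\lesssim T^{1/2}$, Grönwall's inequality with $\sigma=s$ improves the norm bound in (3.3), provided that $M_1$ is large and $T$ is small. The solution stays in the interior of $K_1$ as in Subsection 7.2. The case $\sigma=n+2$ and the continuation criterion complete the proof. ∎
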